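\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\dlog}{\mathop{}\!\mathrm{d}^{\times}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Zrepl}{Z^{\mathsf{repl}}_n}
\newcommand{\eqd}{\overset{\mathrm{d}}{=}}
\DeclareMathOperator{\Gam}{Gamma}
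\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singular values of the KPZ propagator]{The singular values of the KPZ propagator\\ and polymer replicas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solution operator of the stochastic heat equation with multiplicative space-time white noise, acting on $L^2(\R)$ and observed on the positive half-line with weight $\e^{-x/2}$.
We prove that, at every finite time $t$, its singular values are jointly distributed as $\exp(t^{1/3}\fa_k/2-t/24)$, where $(\fa_k)$ is the GOE Airy point process.
In particular, the logarithm of its norm is exactly Tracy-Widom distributed, without any large time limit.
The partition function of two polymer replicas is almost surely the sum of the squared singular values, weighted by independent chi-squared variables.
We deduce these results from lattice versions, in which the singular values of a log-gamma transfer matrix are powers of the hard edge points of the Laguerre orthogonal ensemble.
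The main tool is a volume preserving correspondence between polymer environments and factorized periodic difference operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

At zero temperature, some directed polymer models are described by random matrices exactly, at finite size.
Through the Robinson-Schensted-Knuth (RSK) correspondence, the last passage time in an exponential environment has the law of the top eigenvalue of a complex Wishart matrix~\cite{Joh}.
Reflection symmetries of the environment lead to orthogonal and symplectic ensembles~\cite{BR}.

At positive temperature, the geometric RSK correspondence relates the log-gamma polymer~\cite{Sep} to Whittaker measures instead~\cite{COSZ,OSZ}.
Bisi, O'Connell, and Zygouras~\cite{BOZ} constructed the geometric Burge correspondence in order to treat environments that are symmetric about the antidiagonal.
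The relevant observable is the \emph{replica partition function}
\begin{equation}\label{eq:replica}
\Zrepl=\sum_{j}Z_n(j)^2 ,
\end{equation}
where $Z_n(j)$ is the total weight of the directed paths from a fixed site to the $j$-th site of a line at distance $n-1$.
They showed that its law is a marginal of a Whittaker measure and coincides with the law of a symmetric, or half-space, polymer partition function.
They did not pursue the relation with the Gaussian orthogonal ensemble (GOE) that the zero temperature picture suggests.

The continuum version of these models is the \emph{stochastic heat equation}
\begin{equation}\label{eq:SHE}
\partial_t u=\tfrac12\partial_x^2u+\xi u ,
\end{equation}
where $\xi$ is space-time white noise.
The logarithm of a positive solution solves the Kardar-Parisi-Zhang (KPZ) equation.
At finite time, random matrices are known to enter through Laplace transforms.
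Borodin and Gorin~\cite{BG} rewrote the one-point formula of~\cite{ACQ} as a multiplicative functional of the unitary Airy point process.
A GOE analog holds on the half-line~\cite{BBCW,Par}.
Imamura, Mucciconi, and Sasamoto~\cite{IMS1,IMS2} obtained Fredholm determinant and Pfaffian formulas, and with them half-space asymptotics, from a combinatorial dynamics on a cylinder.
In these formulas for polymers, the random matrix points are auxiliary objects rather than observables of the environment.

The quantity~\eqref{eq:replica} is a diagonal entry of a transfer matrix multiplied by its transpose.
It therefore points to the \emph{singular values} of the transfer matrix, whose logarithms give the finite time Lyapunov exponents.
The transfer matrix as a whole has been considered in the physics literature, see e.g.~\cite{MSMK}.
The rigorous results on singular values that we know of are asymptotic: Kotowski and Vir\'ag~\cite{KV} and Barraquand, Corwin, and Dimitrov~\cite{BCD} estimated extreme singular values of a related matrix by comparing them with partition functions.
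Exact spectral results are available for noise that does not depend on time, through the stochastic Airy operator~\cite{RRV} and its semigroup~\cite{GS}.

\subsection{Contributions of this work}

We show that the GOE edge is present in equation~\eqref{eq:SHE} at every time.
Let $\cZ_t(x,y)$ be the propagator of~\eqref{eq:SHE} on the whole line, and define $\cA_t\colon L^2(\R)\to L^2(0,\infty)$ by
\begin{equation}\label{eq:At}
(\cA_tu_0)(x):=\e^{-x/2}\int_\R \cZ_t(x,y)u_0(y)\diff y .
\end{equation}
Our main result, Theorem~\ref{thm:main}, states that the singular values $\fs_1>\fs_2>\cdots$ of $\cA_t$ satisfy
\begin{equation}\label{eq:main}
(\fs_k)_{k\ge1}\eqd\Big(\exp\Big(\frac{t^{1/3}}{2}\,\fa_k-\frac{t}{24}\Big)\Big)_{k\ge1}
\qquad\text{for every } t>0 .
\end{equation}
Here $\fa_1>\fa_2>\cdots$ is the GOE Airy point process, normalized so that $\fa_1$ has the Tracy-Widom distribution $F_{\rm GOE}$.
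This gives the exact law of the largest amplification of an initial condition, the supremum being taken over all of $L^2(\R)$ after the noise is revealed.
It also gives the exact law of the distance of $\cA_t$ from the operators of any given rank, which measures how fast the equation forgets its initial condition.
We further prove the almost sure decomposition
\begin{equation}\label{eq:mainrepl}
\int_\R\cZ_t(0,y)^2\diff y=\sum_{k\ge1}\psi_k(0)^2\,\fs_k^2 ,
\end{equation}
where the squared boundary values $\psi_k(0)^2$ of the singular functions are independent $\chi^2_1$ variables, independent of $(\fs_k)$.
The law of the single number~\eqref{eq:mainrepl} is the one that \cite{BOZ} and~\cite{BBCW,Par} together would lead one to expect.
What is new, to our knowledge, is that the whole GOE process is the spectrum of the propagator, and thus a function of the noise.

These statements are limits of exact statements for the log-gamma polymer, collected in Theorem~\ref{thm:lattice}.
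For arbitrary parameters, we extend the triangular environment of~\cite{BOZ} to a semi-infinite strip and prove the analog of~\eqref{eq:mainrepl}.
We characterize the singular values through a limit of explicit finite ensembles.
When the parameters are in arithmetic progression, the singular values of the $n$-step transfer matrix are, up to an explicit constant, the $(-n)$-th powers of the orthogonal Bessel point process.

The geometric Burge correspondence does not give access to singular values, and we replace it with a \emph{spectral correspondence}.
The boundary values of the singular vectors solve a linear difference equation with periodic coefficients.
Factorizing that equation produces a new positive array, whose row products are the inverse squared singular values.
As in~\cite{OSZ,BOZ}, the key facts are that this map preserves volume in log-log variables and transforms the gamma densities explicitly.
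The resulting density is linear in a single determinant, and can be integrated by Laplace expansion.

Several ingredients have well-known antecedents.
We compute a Jacobian by comparing two reductions of a symmetric matrix, as in~\cite{DE} and, for band matrices, \cite{BV}.
The positivity argument is that of oscillation theory~\cite{GK}.
Reordering the factors of a periodic operator is the geometric $R$-matrix, see~\cite{LP}.
Parameters that shift after each period appear in~\cite{IMS1}, and our use of Gauss's multiplication formula parallels~\cite{KS}.

\vskip 2mm\noindent
{\bfseries Organization of the article.}
Section~\ref{sec:diff} deals with periodic difference operators and evaluates the basic integral.
In Section~\ref{sec:corr} we construct the spectral correspondence and solve a finite model.
Section~\ref{sec:lattice} passes from this model to the log-gamma polymer.
In Section~\ref{sec:SHE} we prove~\eqref{eq:main} and~\eqref{eq:mainrepl}, using a convergence result whose proof is given in the appendix.

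\section{Periodic difference operators}\label{sec:diff}

In this section we parametrize certain families of quasi-periodic sequences by positive arrays, and compute an integral over these arrays.

Throughout, we fix $n\ge1$ and parameters $\alpha_1,\dots,\alpha_n>0$, extended by
\[
\alpha_{i+n}:=\alpha_i+1 .
\]
We write $[j]:=\{1,\dots,j\}$, denote by $\Delta$ the absolute value of the Vandermonde determinant, and set $\dlog x:=\prod_i\diff x_i/|x_i|$ for any finite array $x$.
Vectors are rows.

For $\lambda>0$, let $E_\lambda$ be the space of sequences $f\colon\Z\to\R$ with $f(k+n)=\lambda f(k)$, with coordinates $f(1),\dots,f(n)$.
For a positive $n$-periodic sequence $y$, set
\[
(T_yf)(k):=f(k)-y(k)f(k+1),\qquad \mu:=y(1)\cdots y(n).
\]
On $E_\lambda$, the operator $I-T_y$ is a weighted cyclic shift whose $n$-th power is $\lambda\mu I$.
Hence
\begin{equation}\label{eq:Tinv}
\det T_y|_{E_\lambda}=1-\lambda\mu ,\qquad
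(T_y|_{E_\lambda})^{-1}=\frac1{1-\lambda\mu}\sum_{r=0}^{n-1}(I-T_y)^r\quad\text{if }\lambda\mu\ne1 .
\end{equation}
Call a sequence \textbf{definite} if it is everywhere positive or everywhere negative.
By~\eqref{eq:Tinv}, $T_y^{-1}$ preserves definiteness, and it preserves the sign when $\lambda\mu<1$.

Let $\lambda_1,\dots,\lambda_N>0$ be distinct and let $f_i\in E_{\lambda_i}$.
For $I=\{i_1<\dots<i_j\}$, define
\[
C_I(k):=\det\big(f_{i_p}(k+j+1-q)\big)_{p,q\in[j]} .
\]
The family $(f_1,\dots,f_N)$ is \textbf{admissible} if $C_{[j]}$ is definite for all $j\in[N]$.
As long as the $h_j$ below are definite, we can define recursively
\begin{equation}\label{eq:hy}
h_j:=T_{y_{j-1}}\cdots T_{y_1}f_j ,\qquad y_j(k):=\frac{h_j(k)}{h_j(k+1)} .
\end{equation}
Then $y_j$ is positive and periodic, $T_{y_j}h_j=0$, and $\mu_j:=y_j(1)\cdots y_j(n)=1/\lambda_j$.
In the $q$-th column of $C_{[j]}(k)$, replace each $f_p$ with $T_{y_{q-1}}\cdots T_{y_1}f_p$.
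This adds a combination of earlier columns and makes the matrix triangular, so
\begin{equation}\label{eq:Ch}
C_{[j]}(k)=\prod_{i=1}^jh_i(k+j+1-i).
\end{equation}
By induction, the family is admissible if and only if all of $h_1,\dots,h_N$ are definite.

\begin{lemma}\label{lem:order}
Admissibility does not depend on the order of the family.
In particular, in an admissible family every $C_I$, and every $f_i$, is definite.
If moreover all $f_i>0$ and $\lambda_1>\dots>\lambda_N$, then all $C_I>0$.
\end{lemma}

\begin{proof}
Exchanging $f_j$ and $f_{j+1}$ affects only $C_{[j]}$, apart from signs.
The new $h_j$ is $T_{y_j}^{-1}h_{j+1}$, which is definite, so the new $C_{[j]}$ is definite.
If the $\lambda_i$ decrease, then $f_j=T_{y_1}^{-1}\cdots T_{y_{j-1}}^{-1}h_j$ has the sign of $h_j$.
The last claim follows from~\eqref{eq:Ch}, applied to the subfamily indexed by $I$.
\end{proof}

For an admissible family, set $v_k:=(f_1(k),\dots,f_N(k))$ and
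\[
P(k):=|\det(v_{k+1},\dots,v_{k+N})| ,\qquad Y(k):=\sum_{j=1}^Ny_j(k).
\]
The operator $T_{y_N}\cdots T_{y_1}$ annihilates every $f_i$.
Therefore $Y(k)$ is the coefficient of $v_{k+1}$ when $v_k$ is expanded in the basis $v_{k+1},\dots,v_{k+N}$.
In particular, neither $P$ nor $Y$ depends on the order of the family.
By~\eqref{eq:Ch},
\begin{equation}\label{eq:Pratio}
\frac{P(k)}{P(k-1)}=\prod_{j=1}^N\frac1{y_j(k+N-j)} .
\end{equation}

\begin{proposition}\label{prop:voly}
The map $(\lambda,f)\mapsto(y,(f_i(n))_i)$ is a bijection from admissible families of positive sequences onto pairs made of a positive $N\times n$ array with distinct $\mu_j$ and a point of $\R_{>0}^N$.
Moreover,
\begin{equation}\label{eq:voly}
\frac{\Delta(\lambda)\diff\lambda\diff f}{P(1)\cdots P(n)}=\dlog y\,\prod_{i=1}^N\dlog f_i(n).
\end{equation}
Consequently, reordering the family induces a transformation of $y$ that preserves $\dlog y$.
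\end{proposition}

\begin{proof}
The array $y$ determines each $h_j$, and hence each $f_j$, up to a scalar.
This gives the bijection.
For fixed $\lambda$, the map $f\mapsto h$ is block triangular, so~\eqref{eq:Tinv} yields $\diff h=\Delta(\lambda)\prod_j\lambda_j^{-(N-j)}\diff f$.
By~\eqref{eq:Ch},
\[
P(1)\cdots P(n)=\prod_j\lambda_j^{N-j+1}\,|h_j(1)\cdots h_j(n)| .
\]
The left-hand side of~\eqref{eq:voly} is thus $\dlog\lambda\dlog h=\dlog y\prod_j\dlog h_j(n)$.
Finally, $h_j(n)/f_j(n)$ is a function of $y$.
\end{proof}

The ratio $Q:=P(n-1)/\prod_if_i(n)$ also depends only on $y$.
On the arrays with $\mu_1<\dots<\mu_N$, consider the measure
\begin{equation}\label{eq:MN}
\mathfrak M_N:=Q\,\prod_{b=0}^{n-1}\Big(\frac{P(b)}{P(b-1)}\Big)^{-\alpha_{N+b}}\e^{-Y(b)}\,\dlog y .
\end{equation}
Let $G_m(\mu)\dlog\mu$ be the image of the measure $\prod_{k=m}^{m+n-1}x_k^{\alpha_k}\e^{-x_k}\dlog x_k$ on $\R_{>0}^n$ under the product of the coordinates.
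Thus $G_m$ is the Meijer $G$-function with Mellin transform $\prod_{k=m}^{m+n-1}\Gamma(z+\alpha_k)$.

\begin{proposition}\label{prop:det}
The image of $\mathfrak M_N$ under $y\mapsto(\mu_1,\dots,\mu_N)$ is
\begin{equation}\label{eq:detG}
\det\big(G_m(\mu_i)\big)_{m,i\in[N]}\dlog\mu ,\qquad 0<\mu_1<\dots<\mu_N .
\end{equation}
In particular, $\mathfrak M_N$ is finite.
\end{proposition}

\begin{proof}
Let $\alpha^{N}$ be the $n$-periodic sequence that agrees with $\alpha$ on $\{N,\dots,N+n-1\}$.
By~\eqref{eq:Pratio},
\begin{equation}\label{eq:product}
Q^{-1}\mathfrak M_N=\prod_{j=1}^N\prod_{k=1}^ny_j(k)^{\alpha^{N}(k+j)}\e^{-y_j(k)}\dlog y .
\end{equation}
By Proposition~\ref{prop:voly} and~\eqref{eq:MN}, this product measure, taken on all arrays with distinct $\mu_j$, is invariant under reordering.

We use induction on $N$.
For $N=1$ we have $Q=1$, and the claim is the definition of $G_1$.
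For $N>1$, expand $P(n-1)=C_{[N]}(n-1)$ along its last column:
\[
Q=\sum_{i=1}^N(-1)^{N-i}\frac{C_{[N]\setminus\{i\}}(n)}{\prod_{l\ne i}f_l(n)} .
\]
The fractions are positive by Lemma~\ref{lem:order}.
To integrate the $i$-th one, reorder the family by moving $f_i$ to the last place.
Let $Q'$ be the function $Q$ of the first $N-1$ rows of the new array.
By~\eqref{eq:Pratio}, the fraction equals
\[
Q'\prod_{j=1}^{N-1}\frac1{y_j(N+n-1-j)} .
\]
In the first $N-1$ rows of~\eqref{eq:product}, this monomial lowers the exponent $\alpha_{N+n-1}$ to $\alpha_{N-1}$, so it turns $\alpha^N$ into $\alpha^{N-1}$.
These rows therefore carry the measure $\mathfrak M_{N-1}$, while the last row contributes $G_N(\mu_i)\dlog\mu_i$.
Each term is finite, and by the induction hypothesis their alternating sum is the expansion of~\eqref{eq:detG} along the row $m=N$.
\end{proof}

\section{The spectral correspondence and its properties}\label{sec:corr}

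In this section we associate an admissible family with every polymer environment, and show that the resulting map preserves volume.

Let $N\in\N\cup\{\infty\}$.
An \textbf{environment} is a positive array $g=(g_i^{(s)})$, with $1\le i\le N$ and $0\le s\le n$.
We place $g_i^{(s)}$ in the box $(i,i+s)$, i.e.\ in row $i$ and column $i+s$, and call $s$ its \textbf{slice}.
Define weights and exponents by
\[
w_i^{(s)}:=\begin{cases}(g_i^{(s)})^{-1}&0<s<n,\\ (g_i^{(s)})^{-1/2}&s=0,n,\end{cases}
\qquad
\theta_i^{(s)}:=\begin{cases}\alpha_i+\alpha_{i+s}&0<s<n,\\ \frac12(\alpha_i+\alpha_{i+s})&s=0,n.\end{cases}
\]
Let $\sw^{(s)}$ and $\sg^{(s)}$ be the corresponding $N\times N$ diagonal matrices.
Let $J$ have ones on the diagonal and on the superdiagonal, and zeros elsewhere.
Set
\[
B_s:=\sw^{(s)}J\sw^{(s-1)}\cdots J\sw^{(0)},\qquad A:=B_n,\qquad K:=A^\T A .
\]
The matrix $A$ is the \textbf{transfer matrix}.
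Its entry $A_{ij}$ is the total weight of the paths from $(i,i+n)$ to $(j,j)$ with steps $(1,0)$ and $(0,-1)$.
When $N=\infty$, we assume that $w_i^{(s)}\to0$ as $i\to\infty$.
Then $A$ is compact on $\ell^2(\N)$, and it is injective because each of its factors is.

Let $\lambda_1\ge\lambda_2\ge\dots>0$ be the eigenvalues of $K$, with orthonormal eigenvectors $\phi_i$.
The singular values of $A$ are $\sigma_i:=\sqrt{\lambda_i}$.
Define
\[
v_k:=e_1B_{k-1}\quad(1\le k\le n),\qquad v_{k+n}:=v_kK .
\]
For $k\le n$, the entry $v_k(j)$ is the partition function from $(1,k)$ to $(j,j)$.
In particular, the replica partition function~\eqref{eq:replica} is $\Zrepl=\|v_n\|^2$.
Define $f_i\in E_{\lambda_i}$ and the \textbf{spectral weights} $\gamma_i$ by
\begin{equation}\label{eq:gamma}
f_i(k):=\langle v_k,\phi_i\rangle\quad(k\ge1),\qquad \gamma_i:=\frac{f_i(n)^2}{\lambda_i},
\qquad\text{so that}\qquad \Zrepl=\sum_i\gamma_i\sigma_i^2 .
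\end{equation}
For finite $N$, the $v_k$ are the vectors of Section~\ref{sec:diff} written in another orthonormal basis.
We will need the minors
\[
P_j(b):=\det\big(v_{b+q}(p)\big)_{p,q\in[j]},\qquad 1\le j\le N,\quad 0\le b\le n .
\]

\begin{lemma}\label{lem:tri}
For $0\le b<n$ and $1\le q\le N$ we have $v_{b+q}=u_{b,q}B_b$, where $u_{b,1}=e_1$ and, for $q\ge2$, $u_{b,q}=u'J$ with $u'$ supported on $[q-1]$.
Moreover, for $0\le b\le n$,
\begin{equation}\label{eq:monomial}
P_j(b)=\prod_{i=1}^j\prod_{s=0}^n\big(w_i^{(s)}\big)^{\lfloor\frac{j+b-i}{n}\rfloor+\lfloor\frac{j+b-i-s}{n}\rfloor+1}.
\end{equation}
\end{lemma}

\begin{proof}
By definition, we can take
\[
u_{b,q}=\begin{cases}e_1\,\sw^{(b+q-1)}J\cdots\sw^{(b+1)}J&\text{if }b+q\le n,\\
v_{b+q-n}A^\T\,\sw^{(n)}J\cdots\sw^{(b+1)}J&\text{if }b+q>n.\end{cases}
\]
Multiplication by $J$ extends a support by one step to the right, whereas $A^\T$ and the diagonal matrices do not extend it to the right.
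By induction, $v_k$ is supported on $[k]$, and the first claim follows.

For $b<n$, it follows that $P_j(b)$ is the product of $u_{b,1}(1)\cdots u_{b,j}(j)$ and the leading $j\times j$ minor of $B_b$.
The entry $u_{b,q}(q)$ is the weight of the single path that always moves as far right as possible.
This path runs through every row and every column whose index is smaller than $b+q$ and congruent to it modulo $n$.
It then runs through the boxes of column $b+q$ that have $s>b$.
The minor of $B_b$ is the product of the weights with $i\le j$ and $s\le b$, which are the remaining boxes of the columns $1,\dots,j+b$ in the first $j$ rows.
Hence the exponent of $w_i^{(s)}$, for $i\le j$, is
\[
\#\{k\colon i<k\le j+b,\ k\equiv i\}+\#\{k\colon i+s\le k\le j+b,\ k\equiv i+s\},
\]
as claimed.
The case $b=n$ follows from $P_j(n)=P_j(0)\prod_{i\le j}A_{ii}^2$.
\end{proof}

\begin{proposition}\label{prop:adm}
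The eigenvalues of $K$ are simple, and $(f_1,\dots,f_j)$ is admissible for every finite $j\le N$.
\end{proposition}

\begin{proof}
All minors of $J$ are nonnegative.
The minor with rows $I$ and columns $I'$ is positive if $I'=I$, or if $I'$ is obtained by increasing one element of $I$ by one.
By the Cauchy-Binet formula, the same holds for $A$ and for $K$.
The exterior power $\wedge^jK$ is therefore compact, symmetric, entrywise nonnegative, and irreducible.
By the Perron-Frobenius theorem, its top eigenvalue $\lambda_1\cdots\lambda_j$ is simple, and all coordinates of $\phi_1\wedge\dots\wedge\phi_j$ have the same strict sign.
Simplicity gives $\lambda_j>\lambda_{j+1}$ for $j<N$.

By Lemma~\ref{lem:tri}, for $0\le b<n$ the vector $v_{b+1}\wedge\dots\wedge v_{b+j}$ is a positive multiple of the exterior product of the first $j$ rows of $B_b$.
It is thus nonnegative and nonzero.
Its inner product with $\phi_1\wedge\dots\wedge\phi_j$ is $(-1)^{j(j-1)/2}C_{[j]}(b)$, which consequently has a strict sign independent of $b$.
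Quasi-periodicity extends this to all $b\in\Z$.
\end{proof}

By Lemma~\ref{lem:order}, we may choose the signs of the $\phi_i$ so that $f_i>0$.
For the rest of this section, $n\le N<\infty$.
Through~\eqref{eq:hy} we obtain the \textbf{spectral correspondence} $g\mapsto(y,\gamma)$.
To state its properties, we set
\[
D_s:=\sum_{i=1}^Ng_i^{(s)},\qquad
R_i^{(s)}:=\sum_{i\le i_s\le\dots\le i_n\le N}g_{i_s}^{(s)}\cdots g_{i_n}^{(n)},\qquad R_i^{(n+1)}:=1 .
\]

\begin{proposition}\label{prop:ident}
We have that
\begin{gather}
Y(b)=D_b\quad(0<b<n),\qquad Y(0)=R_1^{(0)},\qquad \sum_i\gamma_i=D_n,\label{eq:sums}\\
\prod_{i,s}\big(g_i^{(s)}\big)^{\theta_i^{(s)}}=Q\,\prod_{b=0}^{n-1}\Big(\frac{P(b)}{P(b-1)}\Big)^{-\alpha_{N+b}}\prod_i\gamma_i^{1/2}.\label{eq:prods}
\end{gather}
\end{proposition}

\begin{proof}
Let $\epsilon:=e_1J^{-1}=(1,-1,1,\dots)$, so that $J\epsilon^\T=\pm e_N^\T$.
By Lemma~\ref{lem:tri}, the functional $v\mapsto vB_b^{-1}\epsilon^\T$ equals $1$ at $v_{b+1}$ and vanishes at $v_{b+2},\dots,v_{b+N}$.
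Hence $Y(b)=v_bB_b^{-1}\epsilon^\T$.
For $0<b<n$, this is $e_1J^{-1}\sg^{(b)}\epsilon^\T=D_b$.
Next, $v_nA^{-1}=\epsilon(\sw^{(n)})^{-1}$, so $\sum_i\gamma_i=\|v_nA^{-1}\|^2=D_n$.
Since $v_0=v_nA^{-1}(A^\T)^{-1}$, transposition gives
\[
Y(0)=\epsilon\,\sg^{(0)}J^{-1}\sg^{(1)}\cdots J^{-1}\sg^{(n)}\epsilon^\T=R_1^{(0)} .
\]

We turn to~\eqref{eq:prods}.
As $P(b+n)=P(b)(\det A)^2$, formula~\eqref{eq:monomial} with $j=N$ gives $P(b)$ for every $b\in\Z$.
The right-hand side of~\eqref{eq:prods} is $P(n-1)(\det A)^{-1}$ times the product over $b$.
In it, the weight of the box $(i,k)$ has exponent
\[
\Big\lfloor\frac{N+n-1-i}n\Big\rfloor+\Big\lfloor\frac{N+n-1-k}n\Big\rfloor-\alpha^N(i)-\alpha^N(k)=-\alpha_i-\alpha_k .
\]
This is also its exponent on the left-hand side.
\end{proof}

\begin{theorem}\label{thm:volume}
The spectral correspondence is a bijection from environments onto the pairs $(y,\gamma)$ of positive arrays with $\mu_1<\dots<\mu_N$.
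It maps $\dlog g$ to a constant multiple of $\dlog y\dlog\gamma$.
\end{theorem}

\begin{proof}
Consider arbitrary data $(v_1,\dots,v_n,K)$, with $v_k\in\R^N$ and $K$ symmetric, and extend them by $v_{k+n}=v_kK$.
The orthogonal group acts on such data.
Call the data \emph{reduced} if, for all $k\in[N]$, $v_k$ is supported on $[k]$ and $\ell_k:=v_k(k)>0$.
Put $\ell_k:=1$ for $k\le0$.
By Gram-Schmidt, every orbit with $v_1,\dots,v_N$ independent contains exactly one reduced point.
For reduced data, $K_{ij}=0$ when $j>i+n$, and the free coordinates are
\[
\kappa_{j,b}:=\begin{cases}v_{j+b}(j)&\text{if }j+b\le n,\\ K_{j+b-n,\,j}&\text{if }j+b>n,\end{cases}
\qquad j\in[N],\quad0\le b\le n .
\]
They are subject only to $\kappa_{j,0}=\ell_j/\ell_{j-n}>0$.

Order the pairs $(j,b)$ lexicographically.
The recursion $v_{k+n}(p)=\sum_{r\le k}v_k(r)K_{rp}$ shows that the matrix defining $P_j(b)$ involves no coordinate later than $\kappa_{j,b}$.
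Moreover, $\kappa_{j,b}$ occurs only in its corner entry $v_{j+b}(j)$, with coefficient $\ell_{j+b-n}$.
Thus, with $P_0(b):=1$,
\begin{equation}\label{eq:triangular}
P_j(b)=\ell_{j+b-n}P_{j-1}(b)\,\kappa_{j,b}+(\text{a function of earlier coordinates}).
\end{equation}

\emph{Bijectivity.}
Let $\mathcal H$ be the set of reduced data for which all $P_j(b)>0$.
By~\eqref{eq:triangular}, these minors determine the point of $\mathcal H$.
On the other hand, the linear map $\log g\mapsto(\log P_j(b))$ given by~\eqref{eq:monomial} is triangular with nonzero diagonal.
Hence environments are in bijection with $\mathcal H$.
By Proposition~\ref{prop:adm}, each point of $\mathcal H$ gives an admissible family, and this family determines the orbit.
Conversely, take an admissible family, let $K$ be the diagonal matrix of the $\lambda_i$, and pass to the reduced point of the orbit.
By Cauchy-Binet and Lemma~\ref{lem:order},
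\[
P_j(0)P_j(b)=\det\big(\langle v_p,v_{b+q}\rangle\big)_{p,q\in[j]}=\sum_{|I|=j}C_I(0)C_I(b)>0 ,
\]
so this point lies in $\mathcal H$.
Proposition~\ref{prop:voly} now gives the bijection.

\emph{Volume.}
We compute in two ways the measure that the Lebesgue measure on the data induces on orbits.
Diagonalizing $K$ gives a constant times $\Delta(\lambda)\diff\lambda\diff f$.
Alternatively, for $k=1,\dots,N$ in turn, rotate the last $N-k+1$ coordinates of $v_k$ (if $k\le n$) or of row $k-n$ of $K$ (if $k>n$) onto the positive $k$-th axis.
Polar coordinates give a constant times
\[
\prod_k\Big(\frac{\ell_k}{\ell_{k-n}}\Big)^{N-k}\diff\kappa=\prod_k\ell_k^{\min(n,N-k)}\diff\kappa .
\]
On $\mathcal H$, equation~\eqref{eq:triangular} yields
\[
\diff\kappa=\prod_{j,b}\frac{\diff P_j(b)}{\ell_{j+b-n}P_{j-1}(b)}
=\frac{P(0)\cdots P(n)}{\prod_k\ell_k^{\min(n,N-k)+1}}\prod_{j,b}\dlog P_j(b).
\]
We have $P(0)=\prod_k\ell_k$, and $\prod_{j,b}\dlog P_j(b)$ is a constant times $\dlog g$.
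Therefore $\Delta(\lambda)\diff\lambda\diff f$ is a constant times $P(1)\cdots P(n)\dlog g$, and we conclude by~\eqref{eq:voly}.
\end{proof}

Combining Theorem~\ref{thm:volume} with Propositions~\ref{prop:ident} and~\ref{prop:det}, we obtain an exactly solvable finite model.

\begin{corollary}\label{cor:finite}
The measure
\begin{equation}\label{eq:PN}
\prod_{i,s}\big(g_i^{(s)}\big)^{\theta_i^{(s)}}\exp\big(-R_1^{(0)}-D_1-\dots-D_n\big)\dlog g
\end{equation}
is finite.
Under its normalization $\P_N$, the $\gamma_i$ are independent $\Gam(1/2)$ variables, independent of the eigenvalues.
The law of $(\mu_i)=(1/\lambda_i)$ is proportional to~\eqref{eq:detG}.
\end{corollary}

Here and below, $\Gam(\theta)$ has shape $\theta$ and rate one.

\section{Singular values of the log-gamma polymer}\label{sec:lattice}

In this section we study the semi-infinite environment in which the $g_i^{(s)}\sim\Gam(\theta_i^{(s)})$ are independent.
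Its restriction to the first $n$ columns is, after a reflection, the replica environment of~\cite[Section~6]{BOZ} with parameters $\alpha_1,\dots,\alpha_n$ and $\beta=1$.

For $\nu>0$, let $x_1<\dots<x_N$ follow the Laguerre orthogonal ensemble, with density proportional to $\Delta(x)\prod_ix_i^{\nu-1}\e^{-x_i}$.
As $N\to\infty$, the sequence $(\sqrt{8Nx_k})_{k\ge1}$ converges in law~\cite{RR}; this also follows from the proof below.
We call the limit $\fj_1<\fj_2<\cdots$ the \textbf{orthogonal Bessel process} with parameter $\nu$.

\begin{theorem}\label{thm:lattice}
Let $\sigma_1>\sigma_2>\cdots$ be the singular values of the semi-infinite log-gamma transfer matrix.
\begin{enumerate}
\item[(i)] The spectral weights $\gamma_k$ are independent $\Gam(1/2)$ variables, independent of $(\sigma_k)$, and $\Zrepl=\sum_k\gamma_k\sigma_k^2$ almost surely.
\item[(ii)] The sequence $(\sigma_k^2/\sigma_1^2)_k$ is the limit in law, as $N\to\infty$, of $(\mu_1/\mu_k)_k$ in the ensemble~\eqref{eq:detG}.
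Moreover, almost surely,
\begin{equation}\label{eq:weyl}
\sigma_k\sim2\Big(\frac{2n}{\pi k}\Big)^n\qquad\text{as }k\to\infty .
\end{equation}
These two facts determine the law of $(\sigma_k)$.
\item[(iii)] If $\alpha_i=a+(i-1)/n$ for some $a>0$, then
\[
(\sigma_k)_{k\ge1}\eqd\Big(2\Big(\frac{2n}{\fj_k}\Big)^n\Big)_{k\ge1},
\]
where $(\fj_k)$ is the orthogonal Bessel process with parameter $\nu=na$.
\end{enumerate}
\end{theorem}

The measure~\eqref{eq:PN} differs from a product of gamma laws only in that $R_1^{(0)}$ replaces $D_0$.
We first show that, near the first row, the only lasting effect of this change is a rescaling of slice $0$.
Under $\P_N$, set
\[
\rho:=R_1^{(1)},\qquad\tilde g_i^{(0)}:=\rho\,g_i^{(0)},\qquad\tilde g_i^{(s)}:=g_i^{(s)}\quad(s\ge1).
\]

\begin{proposition}\label{prop:local}
As $N\to\infty$, the finite dimensional distributions of $\tilde g$ converge to those of independent $\Gam(\theta_i^{(s)})$ variables.
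For every $N$, the variable $\tilde g_1^{(0)}$ is independent of all other entries of $\tilde g$.
\end{proposition}

\begin{proof}
Let $L_i^{(s)}:=\sum_{i_0\le\dots\le i_{s-1}\le i}g_{i_0}^{(0)}\cdots g_{i_{s-1}}^{(s-1)}$, with $L_i^{(0)}:=1$.
Then $R_1^{(0)}=\sum_ig_i^{(s)}L_i^{(s)}R_i^{(s+1)}$ for each $s$.
Hence, for each fixed $s$, the variables
\[
\Gamma_i^{(s)}:=g_i^{(s)}\big(\mathbf 1_{\{s\ge1\}}+L_i^{(s)}R_i^{(s+1)}\big),\qquad i\in[N],
\]
are independent $\Gam(\theta_i^{(s)})$ variables, and are independent of the other slices of $g$.
Since $\tilde g_i^{(0)}=\Gamma_i^{(0)}R_1^{(1)}/R_i^{(1)}$, the second assertion follows.

We claim that, for $1\le s\le n$ and fixed $M$, the following limits hold in probability:
\[
\text{(a}_s\text{)}\quad R_1^{(s+1)}/R_1^{(s)}\to0,\qquad\qquad\text{(b}_s\text{)}\quad R_M^{(s)}/R_1^{(s)}\to1 .
\]
By~\eqref{eq:sums} and Corollary~\ref{cor:finite}, $R_1^{(n)}=D_n\sim\Gam(N/2)$, which gives (a$_n$).
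Next, (a$_s$) implies (b$_s$), because
\[
0\le R_1^{(s)}-R_M^{(s)}\le R_1^{(s+1)}\sum_{i<M}\Gamma_i^{(s)} .
\]
Now let $0<s<n$.
Every term of $R_1^{(0)}$ with $i_s\le M$ also has $i_0\le M$, so
\[
\sum_{i\le M}g_i^{(s)}\ge\sum_{i\le M}\Gamma_i^{(s)}-\sum_{i\le M}\Gamma_i^{(0)} .
\]
The right-hand side has mean $\sum_{i\le M}\alpha_{i+s}$, of order $M^2$, and standard deviation $O(M)$ uniformly in $N$.
As $R_1^{(s)}\ge R_M^{(s+1)}\sum_{i\le M}g_i^{(s)}$ and $M$ is arbitrary, (b$_{s+1}$) implies (a$_s$).
This proves the claim.

By (b$_1$), $\tilde g_i^{(0)}/\Gamma_i^{(0)}\to1$.
For $s\ge1$ we have $g_i^{(s)}\le\Gamma_i^{(s)}$, so all entries of $\tilde g$ are tight, and so is $\rho L_i^{(s)}$.
It follows that
\[
L_i^{(s)}R_i^{(s+1)}\le\rho L_i^{(s)}\,R_1^{(s+1)}/R_1^{(1)}\to0 .
\]
Thus $\tilde g_i^{(s)}/\Gamma_i^{(s)}\to1$ for every $s$.
In any subsequential limit, slice $s$ has the required law and is independent of the slices $s+1,\dots,n$.
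This identifies the limit.
\end{proof}

\begin{lemma}\label{lem:weyl}
The asymptotics~\eqref{eq:weyl} hold almost surely.
\end{lemma}

\begin{proof}
By the Borel-Cantelli lemma, $g_i^{(s)}/\theta_i^{(s)}\to1$ almost surely as $i\to\infty$.
Hence
\[
A_{i,i+r}=(1+o(1))\,2\Big(\frac n{2i}\Big)^n\binom nr,\qquad0\le r\le n .
\]
We count the singular values that exceed $\eta:=2(n/M)^n$, as $M\to\infty$.
Fix $\varepsilon>0$ and cut $[\varepsilon M,2M]$ into intervals of length about $\varepsilon^2M$.
Delete the first $\varepsilon M$ rows and all entries that cross a cut, including the cut at $2M$.
This is a perturbation of rank at most $\varepsilon M+O(\varepsilon^{-2})$, so it changes the count by at most that much.
The block beyond $2M$ has norm less than $\eta$.
The block at $i\approx zM$, divided by $\eta(2z)^{-n}$, is within $O(\varepsilon)+o(1)$ of $J^n$ in norm.
Up to rank $n$, the matrix $J^n$ is a circulant, with singular values $|2\cos\omega|^n$ at equally spaced $\omega\in[0,\pi)$.
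Letting $M\to\infty$ and then $\varepsilon\to0$, we see that the count divided by $M$ tends to
\[
\frac1\pi\int_0^\pi\!\!\int_0^2\mathbf 1_{\{|\cos\omega|>z\}}\diff z\diff\omega=\frac2\pi .
\]
This is equivalent to~\eqref{eq:weyl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We mark with a tilde the objects built from $\tilde g$ under $\P_N$.
Passing to $\tilde g$ divides all eigenvalues by $\rho$ and leaves the spectral weights unchanged.
Our first aim is to show that
\begin{equation}\label{eq:specconv}
(\tilde\lambda_k,\tilde\gamma_k)_{k\ge1}\ \text{ converges in law to }\ (\lambda_k,\gamma_k)_{k\ge1},
\end{equation}
where the limit refers to the semi-infinite model.

Let $\tilde\lambda'_k$ be the eigenvalues of $\tilde K$ with its first row and column removed.
They satisfy $\tilde\lambda_k\ge\tilde\lambda_k'\ge\tilde\lambda_{k+1}$ and do not depend on $\tilde g_1^{(0)}$.
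All these eigenvalues are tight, since $\tilde\lambda_1\le\|\tilde v_n\|^2/\tilde\gamma_1$.
By passing to a subsequence and using Skorokhod's representation, we may assume that $(\tilde g,\tilde\lambda,\tilde\lambda',\tilde\gamma)$ converges almost surely, coordinatewise, to some $(g,\bar\lambda,\bar\lambda',\bar\gamma)$.
Here $g$ is the log-gamma environment, by Proposition~\ref{prop:local}, and all $\bar\gamma_k>0$.

The min-max principle gives $\bar\lambda_k\ge\lambda_k>0$.
Consider the spectral measure $\sum_k\tilde\gamma_k\tilde\lambda_k\delta_{\tilde\lambda_k}$ of $\tilde v_n$.
As $\tilde K$ is banded, each of its moments is, for large $N$, a fixed polynomial in finitely many weights.
These moments converge to those of the compactly supported measure $\sum_k\gamma_k\lambda_k\delta_{\lambda_k}$, so the measures converge weakly.
Each $\bar\lambda_k$ is then an atom of the limit, and hence an eigenvalue of $K$.

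We next show that the $\bar\lambda_k$ are distinct.
If $\bar\lambda_k=\bar\lambda_{k+1}$, then $\bar\lambda'_k$ is a positive eigenvalue of $AA^\T$.
The continuous variable $g_1^{(0)}$ is independent of the pair formed by $\bar\lambda_k'$ and the remaining entries of $g$.
It is thus enough to check that, with the remaining entries fixed, a given positive number is an eigenvalue for at most one value of $g_1^{(0)}$.
This variable affects only the $(1,1)$ entry of $AA^\T$, and does so strictly monotonically.
If two values shared an eigenvalue, with eigenvectors $\psi$ and $\psi'$, symmetry would give $\psi(1)\psi'(1)=0$.
However, the eigenvector $\psi=\phi_jA^\T$ satisfies $\psi(1)A_{11}=\lambda_j\phi_j(1)$, and $\phi_j(1)=f_j(1)/w_1^{(0)}\ne0$ by Proposition~\ref{prop:adm} and Lemma~\ref{lem:order}.

The $\bar\lambda_k$ are therefore distinct eigenvalues of $K$ in decreasing order, with $\bar\lambda_k\ge\lambda_k$.
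This forces $\bar\lambda_k=\lambda_k$.
Comparing the masses of the atoms gives $\bar\gamma_k=\gamma_k$, and~\eqref{eq:specconv} follows.

Corollary~\ref{cor:finite} and Lemma~\ref{lem:weyl} now give (ii).
The corollary also shows that the $\gamma_k$ are independent $\Gam(1/2)$ variables, independent of the ratios $(\sigma_k/\sigma_1)_k$.
By~\eqref{eq:weyl}, these ratios determine $\sigma_1$.
Together with~\eqref{eq:gamma}, this proves (i).

For (iii), Gauss's multiplication formula shows that the Mellin transform of $G_m$ is a constant times $n^{-nz}\Gamma(nz+\nu+m-1)$.
In the variable $x=n\mu^{1/n}$, the function $G_m$ is thus a constant times $x^{\nu+m-1}\e^{-x}$.
So~\eqref{eq:detG} is the Laguerre orthogonal ensemble, and $\mu_1/\mu_k=(x_1/x_k)^n$.

Take first $n=1$ and $\alpha_1=\nu$.
Then $\tilde\lambda_k=1/(\rho x_k)$ and $\rho\sim\Gam(N/2)$.
By~\eqref{eq:specconv}, $(\sqrt{8Nx_k})_k$ converges in law to $(4/\sigma_k)_k$.
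This is (iii) for $n=1$, and by~\eqref{eq:weyl} it shows that $\fj_k\sim\pi k$ almost surely.
For general $n$, part (ii) gives $(\sigma_k/\sigma_1)_k\eqd((\fj_1/\fj_k)^n)_k$.
Both sequences in (iii) satisfy~\eqref{eq:weyl}, so they are the same function of their ratios.
\end{proof}

We will use the \textbf{hard-to-soft transition}~\cite{RR,DLV}.
In our normalization, it states that
\begin{equation}\label{eq:hardsoft}
\big(\nu^{-1/3}(2\nu-\fj_k)\big)_{k\ge1}\ \text{ converges in law to }\ (\fa_k)_{k\ge1}\quad\text{as }\nu\to\infty ,
\end{equation}
in the sense of finite dimensional distributions.
Indeed, $(\fj_k^2/4)$ is the process $\mathrm{Bessel}_{1,2b}$ of~\cite{DLV} with $b=\nu-1/2$, and it is shown there that the ordered points of $b^{-4/3}(\mathrm{Bessel}_{1,2b}-b^2)$ converge to $(-\fa_k)$.
Asymptotics at fixed temperature follow at once.

\begin{corollary}
Fix $a>0$ and let $\alpha_i=a+(i-1)/n$.
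As $n\to\infty$, jointly in law,
\[
\frac{\log\sigma_k^2+2n\log a}{a^{-2/3}n^{1/3}}\longrightarrow\fa_k\quad(k\ge1),\qquad
\frac{\log\Zrepl+2n\log a}{a^{-2/3}n^{1/3}}\longrightarrow\fa_1 .
\]
\end{corollary}

\begin{proof}
The first limit follows from Theorem~\ref{thm:lattice}(iii) and~\eqref{eq:hardsoft}.
For the second, realize (iii) as an equality, so that $\gamma_1\le\Zrepl/\sigma_1^2\le\fj_1^2\sum_k\gamma_k\fj_k^{-2}$.
By the case $n=1$ of the theorem, $16\sum_k\gamma_k\fj_k^{-2}$ is the inverse of a $\Gam(\nu)$ variable.
Hence $\log(\Zrepl/\sigma_1^2)=O(\log n)$ in probability.
\end{proof}

\section{The stochastic heat equation and the GOE edge}\label{sec:SHE}

In this section we prove the main theorem.
Let $p$ be the standard heat kernel, and define
\begin{equation}\label{eq:chaos}
\cZ_t(x,y):=\sum_{k\ge0}\int_{0<\tau_1<\dots<\tau_k<t}\int_{\R^k}\prod_{l=0}^kp_{\tau_{l+1}-\tau_l}(z_{l+1}-z_l)\prod_{l=1}^k\xi(\diff\tau_l\diff z_l),
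\end{equation}
where $(\tau_0,z_0)=(0,x)$ and $(\tau_{k+1},z_{k+1})=(t,y)$.
Up to a time reversal of the noise, this is the solution of~\eqref{eq:SHE} at $(t,x)$ with initial condition $\delta_y$.
By translation invariance, the operator~\eqref{eq:At} satisfies
\begin{equation}\label{eq:HS}
\E\|\cA_t\|_{\rm HS}^2=\int_0^\infty\e^{-x}\,\E\|\cZ_t(x,\cdot)\|_2^2\diff x=\E\|\cZ_t(0,\cdot)\|_2^2<\infty .
\end{equation}
Let $\fs_1\ge\fs_2\ge\cdots$ be its singular values, with orthonormal right singular functions $\varphi_k\in L^2(\R)$.
The left singular functions are $\psi_k(x):=\fs_k^{-1}\e^{-x/2}\langle\cZ_t(x,\cdot),\varphi_k\rangle$, and this formula also defines $\psi_k(0)$.

\begin{theorem}\label{thm:main}
For every $t>0$,
\[
(\fs_k)_{k\ge1}\eqd\Big(\exp\Big(\frac{t^{1/3}}2\,\fa_k-\frac t{24}\Big)\Big)_{k\ge1}.
\]
The variables $\psi_k(0)^2$ are independent $\chi_1^2$ variables, independent of $(\fs_k)$, and almost surely
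\[
\int_\R\cZ_t(0,y)^2\diff y=\sum_{k\ge1}\psi_k(0)^2\,\fs_k^2 .
\]
\end{theorem}

For the proof, we take the log-gamma environment with
\[
a:=\sqrt{n/t},\qquad\alpha_i:=a+\frac{i-1}n,\qquad\delta:=\frac2a .
\]
For $x\ge0$ and $y\in\R$, put $i:=1+\lfloor x/\delta\rfloor$ and $j:=1+\lfloor y/\delta+n/2\rfloor$, and define
\[
U_n(x,y):=\frac{a^n}{2\delta}A_{ij},\qquad V_n(y):=\frac{a^{n-1/2}}\delta v_n(j).
\]
Both are zero when $j\le0$.
The next statement is a Hilbert-Schmidt form of the intermediate disorder limit of~\cite{AKQ}.
We prove it in the appendix.

\begin{proposition}\label{prop:conv}
As $n\to\infty$, the pair $(U_n,V_n)$ converges in law, in the norm topology of $L^2((0,\infty)\times\R)\oplus L^2(\R)$, to
\[
\e^{t/24}\big(\e^{-x/2}\cZ_t(x,y+t/4),\ \cZ_t(0,y+t/4)\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The integral operator with kernel $U_n$ has singular values $a^n\sigma_k/2$, with right singular functions $\varphi_{n,k}(y)=\delta^{-1/2}\phi_k(j)$.
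By Theorem~\ref{thm:lattice}(iii), these singular values are jointly distributed as $(2\nu/\fj_k)^n$ with $\nu=na$.
Since $n\nu^{-2/3}=t^{1/3}$, it follows from~\eqref{eq:hardsoft} that they converge in law to $\exp(t^{1/3}\fa_k/2)$.
Singular values are continuous in the Hilbert-Schmidt norm, and translation in $y$ is unitary.
By Proposition~\ref{prop:conv}, the same singular values therefore converge in law to $\e^{t/24}\fs_k$.
This proves the first statement.

In particular, the $\fs_k$ are positive and simple, so the projections onto the singular functions are continuous at the limiting operator.
By~\eqref{eq:gamma},
\[
\frac{\langle V_n,\varphi_{n,k}\rangle^2}{(a^n\sigma_k/2)^2}=2\gamma_k .
\]
The left-hand sides converge in law to $\psi_k(0)^2$, jointly with the singular values.
The law and the independence of the $\psi_k(0)^2$ now follow from Theorem~\ref{thm:lattice}(i).
Finally, Bessel's inequality gives $\sum_k\psi_k(0)^2\fs_k^2\le\|\cZ_t(0,\cdot)\|_2^2$.
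By~\eqref{eq:HS}, the two sides have the same finite mean, so they agree almost surely.
\end{proof}

We close with three immediate consequences.
The first concerns all initial conditions simultaneously.
The second uses the fact that $\fs_{k+1}$ is the distance from $\cA_t$ to the operators of rank at most $k$.
In the third, $\tr(\cA_t\cA_t^*)^m=\sum_k\fs_k^{2m}$ is the partition function of $2m$ replicas in the same environment, joined into a closed chain by identifying their final and initial points alternately.

\begin{corollary}
For every $t>0$, the following hold.
\begin{enumerate}
\item[(i)] For all $r\in\R$,
\[
\P\Big(\log\|\cA_t\|+\frac t{24}\le\frac{t^{1/3}}2\,r\Big)=F_{\rm GOE}(r).
\]
\item[(ii)] For all $k\ge1$,
\[
\inf_{\operatorname{rank}F\le k}\frac{\|\cA_t-F\|}{\|\cA_t\|}\eqd\exp\Big(-\frac{t^{1/3}}2(\fa_1-\fa_{k+1})\Big).
\]
\item[(iii)] For all $m\ge1$, a chain of $2m$ replicas at time $t$ is equivalent to two replicas at time $m^3t$:
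\[
\e^{mt/12}\tr(\cA_t\cA_t^*)^m\eqd\e^{m^3t/12}\tr\big(\cA_{m^3t}\cA_{m^3t}^*\big).
\]
\end{enumerate}
\end{corollary}

\appendix

\section{Proof of Proposition~\ref{prop:conv}}

Throughout, $n$ is large and $C$ denotes constants that depend only on $t$.

\vskip 2mm\noindent
{\bfseries Polynomial chaos.}
Place $w_i^{(s)}$ at time $t(n-s)/n$ and position $z=\delta(i-1-(n-s)/2)$.
The polymer paths become trajectories of a simple random walk $(X_r)_{0\le r\le n}$ with steps $\pm\sqrt{t/n}$, whose expectation we denote by $\mathbf E_x$.
Each site occupies a space-time cell of volume $\mathsf v:=\delta t/n=\delta^2/(2a)$.
For $0<s<n$, the shape parameter at position $z$ is $\theta=1+2a(1+z/(2n))\ge2a$.
Therefore
\[
2a\,w_i^{(s)}=\Big(1+\frac z{2n}\Big)^{-1}\Big(1+\frac{\zeta}{\sqrt{\theta-2}}\Big),
\]
where the variables $\zeta$ are independent and centered, with variance one and uniformly bounded fourth moments.

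Let $\widehat U_n$ and $\widehat V_n$ be obtained from $U_n$ and $V_n$ by replacing the weights in the slices $0$ and $n$ with $a^{-1/2}$.
At lattice points,
\[
\widehat U_n(x,y)=\delta^{-1}\,\mathbf E_x\Big[\prod_{0<r<n}2a\,w(r,X_r);\ X_n=y\Big],
\]
where $w(r,X_r)$ is the weight visited at step $r$.
The function $\widehat V_n$ is the same expression with $x=0$ and with the first step conditioned to be negative.
The estimates below apply to it in the same way, without the integral over $x$.

Expand the product in the $\zeta$'s.
The coefficient of the monomial attached to time-ordered sites $(\tau_1,z_1),\dots,(\tau_k,z_k)$, with shape parameters $\theta_l$, is $\mathsf v^{k/2}\Psi_{n,k}$, where
\[
\Psi_{n,k}:=\delta^{-k-1}\,\mathbf E_x\big[H;\ X\text{ visits these sites and }X_n=y\big]\prod_{l=1}^k\sqrt{\frac{2a}{\theta_l-2}},
\qquad H:=\prod_{0<r<n}\Big(1+\frac{X_r}{2n}\Big)^{-1}.
\]
We regard $\Psi_{n,k}$ as a piecewise constant function of all its arguments.

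\vskip 2mm\noindent
{\bfseries Convergence of the kernels.}
Since $|X_r-x|/(2n)\le1/(2a)\le1/2$, Jensen's inequality gives
\begin{equation}\label{eq:Hbound}
H\le\Big(1+\frac x{2n}\Big)^{1-n}\exp\Big(\frac1n\sum_{r=1}^n|X_r-x|\Big)\le\frac C{1+x}\cdot\frac1n\sum_{r=1}^n\sum_\pm\e^{\pm(X_r-x)} .
\end{equation}
Up to a factor at most $\e^{t/2}$, each weight $\e^{\pm(X_r-x)}$ turns $X$ into a walk with independent steps whose probabilities lie in $[1/3,2/3]$.
For all these walks, the $l$-step transition probabilities are at most $C/\sqrt l$, and the maximal displacements are uniformly tight.
By Minkowski's inequality, at fixed lattice times,
\begin{equation}\label{eq:L2bound}
\int\Psi_{n,k}^2\diff x\diff y\diff z\le C^{k+1}\prod_{l=0}^k(\tau_{l+1}-\tau_l)^{-1/2}.
\end{equation}
Summing over the times gives $\|\Psi_{n,k}\|_2^2\le C^{k+1}/\Gamma((k+1)/2)$, which is summable in $k$.

Fix distinct times and fix the positions.
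By the local limit theorem and the invariance principle for random walk bridges, $\Psi_{n,k}$ converges to
\[
\Psi_k:=\prod_{l=0}^kp_{\tau_{l+1}-\tau_l}(z_{l+1}-z_l)\ \mathbf E\Big[\exp\Big(-\frac1{2t}\int_0^tW_\tau\diff\tau\Big)\,\Big|\,W_{\tau_l}=z_l,\ 0\le l\le k+1\Big],
\]
where $W$ is a Brownian motion.
The required uniform integrability holds because $H^2$ satisfies a bound like~\eqref{eq:Hbound}, with exponents $\pm2$.

The convergence also holds in $L^2$.
Indeed, by~\eqref{eq:L2bound}, the times with some gap below $\varepsilon$ contribute an amount that vanishes with $\varepsilon$, uniformly in $n$.
At the other times, \eqref{eq:Hbound} shows that $\Psi_{n,k}$ is uniformly bounded.
It also bounds $\Psi_{n,k}^2$ by a constant times $(1+x)^{-2}$ times a probability density in $(z,y)$ that is uniformly tight around $x$.
We may therefore restrict to a compact set and use bounded convergence.

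\vskip 2mm\noindent
{\bfseries Convergence in law.}
We use~\cite[Theorem~2.3]{CSZ} in the following form.
Suppose that cells of volume $\mathsf v\to0$ carry independent centered variables of variance one, with uniformly integrable squares.
Consider multilinear polynomials whose coefficients of order $k$ are $\mathsf v^{k/2}$ times piecewise constant kernels.
If the kernels converge in $L^2$ for each $k$, and the sums of their squared norms have uniformly small tails, then the polynomials converge in law to the Wiener chaos series with the limiting kernels.

Let $F_n:=(\widehat U_n,\widehat V_n)$, and let $F$ be the pair of chaos series with kernels $\Psi_k$, the second one taken at $x=0$.
By the above, $\langle F_n,h\rangle$ converges in law to $\langle F,h\rangle$ for every $h$ in the Hilbert space.
By orthogonality of the chaoses, $\E\|F_n\|^2\to\E\|F\|^2$.
For every orthogonal projection $\Pi$ of finite rank, Fatou's lemma then gives
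\[
\limsup_n\E\|F_n-\Pi F_n\|^2\le\E\|F-\Pi F\|^2 .
\]
The right-hand side can be made arbitrarily small, so $F_n$ converges in law to $F$ in the norm topology.

The omitted factors $\sqrt a\,w_i^{(n)}$ and $\sqrt a\,w_j^{(0)}$ are independent of each other and of $F_n$.
They have second moments at most $a/(a-1)$, and they tend to $1$ in $L^2$, uniformly over bounded positions.
As $\E\widehat U_n^2$ and $\E\widehat V_n^2$ converge in $L^1$, we obtain $\E\|(U_n,V_n)-F_n\|^2\to0$.

\vskip 2mm\noindent
{\bfseries Identification of the limit.}
We have $\int_0^tW_\tau\diff\tau=tx+\int_0^t(t-\tau)\diff W_\tau$.
By the Cameron-Martin formula, the exponential weight in $\Psi_k$ gives $W$ the drift $-(t-\tau)/(2t)$ and contributes the factor
\[
\exp\Big(-\frac x2+\frac12\int_0^t\frac{(t-\tau)^2}{4t^2}\diff\tau\Big)=\e^{-x/2+t/24}.
\]
Thus $\Psi_k$ is $\e^{-x/2+t/24}$ times the $k$-th kernel in~\eqref{eq:chaos}, with each $z_l$ replaced by $z_l+c(\tau_l)$, where $c(\tau):=\tau/2-\tau^2/(4t)$.
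The map $(\tau,z)\mapsto(\tau,z+c(\tau))$ preserves area, and hence the law of white noise.
Since $c(0)=0$ and $c(t)=t/4$, the limit $F$ has the stated law.
\qed

\end{document}
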